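\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\PP{{\mathbf P}}
\newcommand\kk{{\mathbf k}}
\newcommand\sE{{\mathcal E}}
\newcommand\sF{{\mathcal F}}
\newcommand\sG{{\mathcal G}}
\newcommand\sI{{\mathcal I}}
\newcommand\sO{{\mathcal O}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fp{{\mathfrak p}}
\newcommand\fq{{\mathfrak q}}
\DeclareMathOperator{\rk}{rk}

\title{Rank two bundles on $\PP^n$ have no gaps in their cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a rank two vector bundle $\sE$ on $\PP^n$, over a field of any characteristic, splits as soon as one of the modules $H^l_*(\sE)$, $1\le l\le n-1$, is zero. In particular, isolated cohomology of type $(n,k)$, which Malaspina and Rao excluded for $n\ge 4k$, never occurs. The same criterion holds on the punctured spectrum of a regular local ring that contains a field or is unramified. On $\PP^n$ we also bound each module from below: in characteristic zero, if $4c_2>c_1^2$, then every intermediate cohomology module has length at least $\frac{4}{(n+2)!}(c_2-c_1^2/4)^{(n+1)/2}$.
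\end{abstract}

\section*{Introduction}

Hartshorne \cite{Ha} conjectured that every rank two bundle $\sE$ on $\PP^n$ splits when $n\ge 7$. One approach to the conjecture is to ask what the intermediate cohomology modules $H^l_*(\sE)=\bigoplus_t H^l(\PP^n,\sE(t))$, $1\le l\le n-1$, of a non-split bundle would have to look like. This question makes sense in every characteristic, and also for bundles on the punctured spectrum of a regular local ring, where there is no grading.

By Horrocks \cite{Hor}, these modules cannot all be zero. The Syzygy Theorem of Evans and Griffith \cite{EG} gives $H^1_*(\sE)\neq0$, and so $H^{n-1}_*(\sE)\ne0$ by duality. For $n\ge4$, Mohan Kumar, Peterson and Rao \cite{MPR} proved that at least one further module is non-zero. The work closest to ours is that of Malaspina and Rao \cite{MR}. For $n\ge6$ and $1<k\le n/2$, they say that $\sE$ has isolated cohomology of type $(n,k)$ if its non-zero intermediate modules are exactly $H^1_*$, $H^k_*$, $H^{n-k}_*$ and $H^{n-1}_*$, and they rule this out when $n\ge4k$. Their argument needs a run of about $n/2$ consecutive zero modules.

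Here we show that a single zero module is already impossible. Over any field, a non-split rank two bundle on $\PP^n$ has $H^l_*(\sE)\neq0$ for every $l$ with $1\le l\le n-1$ (Corollary \ref{projective}). We deduce this from the same statement over regular local rings that contain a field or are unramified (Theorem \ref{main}). We then show that none of the modules can be small compared with the discriminant. In characteristic zero, if $4c_2>c_1^2$, then
\[
\sum_t\dim H^l(\PP^n,\sE(t))\ \ge\ \frac{4}{(n+2)!}\Bigl(c_2-\frac{c_1^2}{4}\Bigr)^{(n+1)/2}\qquad (1\le l\le n-1),
\]
and the same holds with a smaller constant in characteristic $p$ (Theorem \ref{bound}). The exponent is the best possible. Our method does not reach bundles of higher rank or arbitrary ramified regular local rings; see Remark \ref{limits}.

The proofs rest on two facts about the length of $H^l_*(S^m\sE)$. It is a convex function of $m$, and in characteristic $p$ its slope near $m=p$ is bounded in terms of the Frobenius pull-back of $\sE$. Together they show that $H^l_*(\sE)=0$ forces $H^l_*(\sE\otimes\sE)=0$, which leads to a contradiction. Several of the tools are borrowed. The lemmas on tensor products in Section 1 use Serre's reduction to the diagonal. They are variants of the positivity and rigidity theorems for Tor of Auslander and Lichtenbaum \cite{Au,L}, whose relation to local cohomology was studied by Huneke and Wiegand \cite{HW}; rigidity is also used in \cite{MR}. Frobenius is combined with length estimates for tensor squares in the work of Walker \cite{W} and VandeBogert \cite{V} on the total rank conjecture. The reduction to characteristic $p$ follows Peskine and Szpiro \cite{PS} and Hochster.

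\section{Free monads and tensor products}

Let $(R,\fm,\kk)$ be a regular local ring of dimension $n+1\ge3$, with punctured spectrum $U$. We write $\ell$ for length. For a vector bundle $\sG$ on $U$, put $H^i(\sG)=H^i(U,\sG)$. The module $H^0(\sG)$ is finitely generated and reflexive. For $1\le i\le n-1$, the module $H^i(\sG)$ has finite length, denoted $h^i(\sG)$.

Cohomology commutes with flat base change. So passing to the completion of $R$ affects neither $h^i(\sG)$ nor the freeness of $\sG$. In characteristic $p$ the Frobenius map $F$ is flat \cite{K}, and for $q=p^e$ we get
\begin{equation}\label{frob}
h^i(F^{e*}\sG)=q^{n+1}h^i(\sG).
\end{equation}
A bundle $\sG$ on $\PP^n$ pulls back to a bundle on the punctured spectrum of $\kk[[x_0,\dots,x_n]]$. The pull-back has intermediate cohomology modules $H^i_*(\sG)$, and it is free if and only if $\sG$ splits.

\begin{definition}
A \emph{free monad} for $\sG$ is a bounded cochain complex $C$ of finite free $R$-modules whose restriction to $U$ has cohomology $\sG$ in degree $0$ and is exact elsewhere. It is a \emph{right monad} if $C^i=0$ for $i<0$.
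\end{definition}

A finite free resolution of $H^0(\sG)$ is a free monad for $\sG$. The dual of a finite free resolution of $H^0(\sG^\vee)$ is a right monad for $\sG$. Locally on $U$, a free monad is homotopy equivalent to $\sG$. Hence a tensor product of free monads is a free monad for the tensor product of the bundles.

\begin{lemma}\label{monad}
Let $C$ be a free monad for $\sG$ with $C^i=0$ for $i<-a$. The natural map $H^i(C)\to H^i(\sG)$ is bijective for $i<n-a$ and injective for $i=n-a$.
\end{lemma}

\begin{proof}
Since $R$ has depth $n+1$, the local hypercohomology $H^i_\fm(C)$ vanishes for $i\le n-a$. Now use the exact sequence
\begin{equation}\label{local}
\cdots\to H^i_\fm(C)\to H^i(C)\to H^i(\sG)\to H^{i+1}_\fm(C)\to\cdots.\qedhere
\end{equation}
\end{proof}

The definition and the lemma apply equally to graded complexes and bundles on a projective space of any dimension, with $H^i_*(\sG)$ in place of $H^i(\sG)$.

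For the rest of this section, $R=V[[x_1,\dots,x_s]]$, where $V$ is either a field or a complete discrete valuation ring. Let $\pi=0$ in the first case, and let $\pi$ be a uniformizer in the second. For $1\le l\le n-1$ put
\[
w^l(\sG)=\ell\bigl(H^l(\sG)/\pi H^l(\sG)\bigr).
\]
This number is zero if and only if $H^l(\sG)=0$, and it equals $h^l(\sG)$ when $V$ is a field. For a module $N$ of finite length we have $\ell(N/\pi N)=\ell(0:_N\pi)$, so this length does not increase on passing to a submodule or a quotient. It follows that $w^l$ is subadditive on short exact sequences of bundles.

\begin{lemma}\label{translate}
For bundles $\sF,\sG$ on $U$ and $1\le l\le n-1$,
\[
w^l(\sF\otimes\sG)\ \ge\ \rk(\sF)\,w^l(\sG)+\rk(\sG)\,w^l(\sF).
\]
\end{lemma}

\begin{proof}
We move the singular points of the two bundles apart. Let $P,Q$ be right monads for $\sF,\sG$, and let $P',Q'$ be their extensions to $R'=R[[z]]$. Let $\sigma$ be the $V[[z]]$-automorphism of $R'$ that sends $x_1$ to $x_1+z$ and fixes the other variables. Put
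\[
C=\sigma^*P'\otimes_{R'}Q',\qquad H=H^l(C),\qquad \bar H=H/\pi H.
\]
Since $C/zC=P\otimes Q$, the module $H/zH$ embeds in $H^l(P\otimes Q)$, which is $H^l(\sF\otimes\sG)$ by Lemma \ref{monad}. Hence
\[
w^l(\sF\otimes\sG)\ge\ell(\bar H/z\bar H).
\]

The primes $\fp=\fm R'$ and $\fq=\sigma(\fp)$ are distinct, and both have quotient ring $\kk[[z]]$. At a prime not containing $\fp$, the complex $Q'$ is homotopy equivalent to a free module of rank $\rk\sG$ in degree $0$. The corresponding statement holds for $\sigma^*P'$ at a prime not containing $\fq$. So $\bar H$ is supported on $V(\fp)\cup V(\fq)$. It is therefore a finitely generated $\kk[[z]]$-module, of rank $\ell(\bar H_\fp)+\ell(\bar H_\fq)$. Moreover $H_\fp\cong(H^l(Q)\otimes_RR'_\fp)^{\oplus\rk\sF}$, so $\ell(\bar H_\fp)=\rk(\sF)w^l(\sG)$. Likewise $\ell(\bar H_\fq)=\rk(\sG)w^l(\sF)$. The rank of $\bar H$ is at most its number of generators over $\kk[[z]]$, which is $\ell(\bar H/z\bar H)$.
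\end{proof}

\begin{lemma}\label{kunneth}
Let $i,j\ge1$ with $i+j\le n-1$. If $H^i(\sF)\ne0$ and $H^j(\sG)\ne0$, then $H^{i+j}(\sF\otimes\sG)\ne0$.
\end{lemma}

\begin{proof}
Let $P,Q$ be right monads for $\sF,\sG$. Write $P$ in variables $x$ and $Q$ in variables $y$, and let $C$ be their tensor product over $V[[x,y]]$. Then $P\otimes_RQ$ is the quotient of $C$ by the regular sequence $x_1-y_1,\dots,x_s-y_s$. If $H^{i+j}(P\otimes_RQ)$ were zero, Nakayama's lemma, applied to one element of the sequence at a time, would give $H^{i+j}(C)=0$. By Lemma \ref{monad}, it is thus enough to show that $H^{i+j}(C)\neq0$.

Choose a cocycle $\alpha\in P^i$ whose class is not in $\pi H^i(P)$. Then $\alpha\notin\partial P^{i-1}+\pi P^i$, since $\pi$ is zero or a non-zero-divisor. Put $R_N=R/(\pi R+\fm^N)$. By Krull's intersection theorem, $\alpha$ has non-zero class in $H^i(P\otimes R_N)$ for large $N$. Choose $\beta\in Q^j$ in the same way. By the K\"unneth formula over $\kk$, the cocycle $\alpha\otimes\beta$ of $C$ has non-zero class in the quotient complex $(P\otimes R_N)\otimes_\kk(Q\otimes R_N)$.
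\end{proof}

Now let $\sE$ have rank two. Since $R$ is factorial, $\wedge^2\sE\cong\sO_U$ and $\sE^\vee\cong\sE$. In every characteristic there are exact sequences
\begin{equation}\label{CG}
0\to S^{m-1}\sE\to\sE\otimes S^m\sE\to S^{m+1}\sE\to0\qquad(m\ge0),
\end{equation}
where $S^{-1}\sE=0$.

\begin{proposition}\label{convex}
Fix $l$ with $1\le l\le n-1$. Let $(a_m)_{m\ge0}$ be either of the sequences $w^l(S^m\sE)$ and $w^l((S^m\sE)^\vee)$. Then $(a_m)$ is convex, and for all integers $q\ge2$ and $1\le m\le q$,
\[
a_m\le\frac m2\,(a_q-a_{q-2}).
\]
\end{proposition}

\begin{proof}
Apply subadditivity to (\ref{CG}) or to its dual, and apply Lemma \ref{translate} to the middle term. This gives $a_{m-1}+a_{m+1}\ge2a_m$ for $m\ge1$. Since $a_0=0$, convexity yields $a_m/m\le a_q/q\le(a_q-a_{q-2})/2$.
\end{proof}

\section{Rank two bundles with one vanishing cohomology module}

In this section $\sE$ is a rank two bundle on $U$ and $1\le l\le n-1$. We use Frobenius to bound the difference $a_q-a_{q-2}$ of Proposition \ref{convex}, beginning with equal characteristic $p$.

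\begin{proposition}\label{charp}
Let $R$ be a power series ring over a field of characteristic $p>0$. Let $q=p^e$ with $e\ge1$. Then for $1\le m\le q$,
\[
h^l(S^m\sE)+h^l((S^m\sE)^\vee)\le m\,q^{n+1}\,h^l(\sE).
\]
\end{proposition}

\begin{proof}
On the projective bundle $f:\PP(\sE)\to U$ we have $0\to\sO(-1)\to f^*\sE\to\sO(1)\to0$. Pulling back by the $e$-th power of the absolute Frobenius of $\PP(\sE)$ gives
\[
0\to\sO(-q)\to f^*F^{e*}\sE\to\sO(q)\to0.
\]
By relative duality $R^1f_*\sO(-q)\cong(S^{q-2}\sE)^\vee$. So we obtain an exact sequence on $U$, together with its dual:
\begin{gather*}
0\to F^{e*}\sE\to S^q\sE\to(S^{q-2}\sE)^\vee\to0,\\
0\to S^{q-2}\sE\to(S^q\sE)^\vee\to F^{e*}\sE\to0.
\end{gather*}
Put $b_m=h^l(S^m\sE)+h^l((S^m\sE)^\vee)$. The two sequences and (\ref{frob}) give $b_q-b_{q-2}\le2q^{n+1}h^l(\sE)$. Proposition \ref{convex} gives $b_m\le\frac m2(b_q-b_{q-2})$.
\end{proof}

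The next two statements are needed only in mixed characteristic. There Frobenius exists only modulo $\pi$, and the vanishing of $H^l(\sE)$ need not survive reduction modulo $\pi$. We get around this with partial Euler characteristics.

Fix a prime $p$. For a finite projective module $W$ over any ring, put $\Omega^i(W)=S^{p-i}W\otimes\wedge^iW$. With the Koszul differential $\kappa:\Omega^i\to\Omega^{i-1}$ these modules form a split exact complex. So $Z^i(W)=\ker\kappa\subseteq\Omega^i(W)$ is projective and commutes with base change. We have $Z^0=S^p$ and $Z^p=0$. If $W$ has rank two, then $Z^1(W)\cong S^{p-2}W\otimes\wedge^2W$ and $Z^i(W)=0$ for $i\ge2$. The following resolution is due to Carter and Lusztig \cite{CL}, and was applied to vanishing theorems by Arapura \cite{Ara}.

\begin{lemma}\label{hooks}
Over a ring of characteristic $p$ there is an exact sequence, functorial in $W$,
\[
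0\to F^*W\to Z^0(W)\to Z^1(W)\to\dots\to Z^{p-1}(W)\to0.
\]
\end{lemma}

\begin{proof}
The de Rham differential $d$ satisfies $d\kappa+\kappa d=p=0$. So, up to sign, $0\to Z^\bullet\to\Omega^\bullet\xrightarrow{\kappa}Z^{\bullet-1}\to0$ is an exact sequence of complexes for $d$. By the Cartier isomorphism, $H^i(\Omega^\bullet)=0$ for $i\ge2$, while $H^0(\Omega^\bullet)$ and $H^1(\Omega^\bullet)$ are copies of $F^*W$, spanned by the elements $v^p$ and $v^{p-1}dv$ respectively. Thus $H^0(Z^\bullet)=F^*W$, and $\kappa:H^1(\Omega^\bullet)\to H^0(Z^\bullet)$ is bijective. The long exact sequence now gives $H^1(Z^\bullet)=H^2(Z^\bullet)=0$ and $H^{i+2}(Z^\bullet)\cong H^i(Z^\bullet)$ for $i\ge1$.
\end{proof}

\begin{proposition}\label{mixed}
Let $R$ be a power series ring over a complete discrete valuation ring of residue characteristic $p>0$. Then
\[
w^l(S^p\sE)-w^l(S^{p-2}\sE)\le p^n\,w^l(\sE).
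\]
\end{proposition}

\begin{proof}
A bar denotes reduction modulo $\pi$. For a bounded complex $D$ such that $H^i_\fm(D)$ has finite length for all $i\le l$, put
\[
\chi_l(D)=\sum_{i\le l}(-1)^{l-i}\,\ell\bigl(H^i_\fm(D)\bigr).
\]
For an exact sequence $0\to D'\to D\to D''\to0$ of such complexes, $\chi_l(D')+\chi_l(D'')-\chi_l(D)$ is the length of the image of $H^l_\fm(D'')\to H^{l+1}_\fm(D')$. Thus $\chi_l$ is subadditive, and it is additive when $H^l_\fm(D'')=0$.

Let $C$ be a free monad in degrees $\le0$ for a bundle $\sG$, possibly zero. By (\ref{local}), $H^i_\fm(C)$ has finite length for $i\le n$, and $H^{l+1}_\fm(C)\cong H^l(\sG)$. The sequence $0\to C\xrightarrow{\pi}C\to\bar C\to0$ therefore gives
\begin{equation}\label{chibar}
\chi_l(\bar C)=\ell\bigl(0:_{H^l(\sG)}\pi\bigr)=w^l(\sG).
\end{equation}

Let $L$ be a finite free resolution of $H^0(\sE)$. Apply $Z^i$ to the simplicial module attached to $L$ by the Dold--Kan correspondence, and let $C_i$ be the normalized complex of the result. It is a bounded complex of finite free modules in degrees $\le0$, and the construction preserves homotopy equivalences \cite{DP}. So $C_i$ is a free monad for $Z^i(\sE)$, and (\ref{chibar}) gives
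\[
\chi_l(\bar C_0)=w^l(S^p\sE),\qquad\chi_l(\bar C_1)=w^l(S^{p-2}\sE),\qquad\chi_l(\bar C_i)=0\quad(i\ge2).
\]
As $\bar R$ is regular of dimension $n$, we also have $\chi_l(F^*\bar L)=p^n\chi_l(\bar L)=p^nw^l(\sE)$.

Lemma \ref{hooks} gives an exact sequence of complexes $0\to F^*\bar L\to\bar C_0\to\dots\to\bar C_{p-1}\to0$. Break it into
\[
0\to F^*\bar L\to\bar C_0\to B_1\to0,\qquad0\to B_i\to\bar C_i\to B_{i+1}\to0,
\]
with $B_p=0$. For $i\ge2$, the complex $B_i$ lies in degrees $\le0$ and is exact on $U$, so $H^l_\fm(B_i)=H^l(B_i)=0$. Descending induction gives $\chi_l(B_i)=0$ for $i\ge2$, and then $\chi_l(B_1)=\chi_l(\bar C_1)$. Subadditivity for the first sequence completes the proof.
\end{proof}

We will use the Syzygy Theorem in the following form: a non-free third syzygy over a regular local ring has rank at least three. This is proved in \cite{EG} for rings containing a field, and follows from \cite{Ho} and \cite{An} in general. If $H^1(\sE)=0$, then $H^0(\sE)$ has depth at least three and is locally free on $U$. It is then a third syzygy of rank two, so $\sE$ is free.

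\begin{theorem}\label{main}
Let $R$ be a regular local ring of dimension $n+1\ge3$ whose completion is a power series ring over a field or over a complete discrete valuation ring. (This holds if $R$ contains a field or is unramified.) Let $\sE$ be a rank two bundle on the punctured spectrum of $R$. If $H^l(\sE)=0$ for one value of $l$ with $1\le l\le n-1$, then $\sE$ is free.
\end{theorem}

\begin{proof}
We may assume that $R=V[[x_1,\dots,x_s]]$, with $V$ as in one of the three cases below.

\medskip\noindent{\bf Case 1.} $V$ is a field of characteristic $p>0$.

Suppose that $\sE$ is not free, and take the least $l\ge1$ with $H^l(\sE)=0$. By the Syzygy Theorem, $l\ge2$. So $H^1(\sE)$ and $H^{l-1}(\sE)$ are non-zero, and Lemma \ref{kunneth} gives $H^l(\sE\otimes\sE)\neq0$. By (\ref{CG}) with $m=1$, we get $H^l(S^2\sE)\ne0$. This contradicts Proposition \ref{charp} with $m=2$ and $q=p$.

\medskip\noindent{\bf Case 2.} $V$ is a discrete valuation ring of residue characteristic $p>0$.

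If $\sE$ is not free, the same argument gives an $l$ with $H^l(\sE)=0$ and $H^l(S^2\sE)\neq0$. But Propositions \ref{convex} and \ref{mixed} give $w^l(S^2\sE)\le p^nw^l(\sE)=0$.

\medskip\noindent{\bf Case 3.} $V=\kk$ is a field of characteristic zero.

Let $Q$ be a right monad for $\sE$, and let $K$ be a minimal free complex quasi-isomorphic to the truncation $\tau_{\le l}Q$. Then $K$ is a free monad for $\sE$. Since $H^l(Q)=0$, we have $K^i=0$ for $i\ge l$. The cone of $K\to Q$ has cohomology only in degrees $>l$, and $R$ has global dimension $n+1$. So this cone is quasi-isomorphic to a free complex in degrees $\ge l-n$. It follows that
\begin{equation}\label{range}
K^i=0\quad\text{unless}\quad l+1-n\le i\le l-1.
\end{equation}
Let $r_i$ be the rank of $\partial^i:K^i\to K^{i+1}$. Then $\rk K^i=r_{i-1}+r_i$ for $i\neq0$, and $\rk K^0=r_{-1}+r_0+2$. For a suitable $N$, the matrices $\partial^i$ have the following properties:
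\begin{itemize}
\item their entries lie in $(x_1,\dots,x_s)$, and $\partial^{i+1}\partial^i=0$;
\item each $x_\nu^N$ lies in the ideal of $r_i\times r_i$ minors of $\partial^i$.
\end{itemize}
These properties say that a certain finite system of polynomial equations over $\mathbf Z[x]$ has a solution in $\kk[[x]]$. By Artin approximation \cite{Ar}, the system has a solution in an \'etale $\kk[x]$-algebra $B$ with $B/(x)B=\kk$. These data descend to a finitely generated subring $A\subset\kk$, and completing along $(x)$ gives a solution in $A[[x]]$. Reduce it modulo a maximal ideal of $A$. We obtain a minimal complex $K'$ over $R'=\kk'[[x]]$, with $\kk'$ finite, whose terms have the same ranks as those of $K$ and which has the two properties above.

At each point of the punctured spectrum of $R'$, the $i$-th differential of $K'$ has rank at least $r_i$. The rank is exactly $r_i$, because $\rk K'^j=r_{j-1}+r_j$ for all $j\ne0$. So $K'$ is a free monad for a rank two bundle $\sE'$. By (\ref{range}) and Lemma \ref{monad}, $H^i(K')\cong H^i(\sE')$ for $i\le l$. In particular $H^l(\sE')=0$, and $\sE'$ is free by Case 1. Hence the only cohomology of $K'$ is a free module in degree $0$. By minimality $K'^i=0$ for $i\ne0$. The same is then true of $K$, so $\sE$ is free.
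\end{proof}

Taking $R=\kk[[x_0,\dots,x_n]]$ gives the statement on projective space.

\begin{corollary}\label{projective}
Let $\sE$ be a rank two bundle on $\PP^n$ over any field. If $H^l_*(\sE)=0$ for one value of $l$ with $1\le l\le n-1$, then $\sE$ splits. In particular, for $n\ge6$ no rank two bundle has isolated cohomology of type $(n,k)$, whatever the value of $k$.
\end{corollary}

For curves in $\PP^3$, the next statement is Gherardelli's theorem.

\begin{corollary}
Let $Y\subset\PP^n$, $n\ge3$, be a local complete intersection of pure codimension two, with $\omega_Y\cong\sO_Y(e)$ for some $e$. If $H^l_*(\sI_Y)=0$ for one value of $l$ with $1\le l\le n-2$, then $Y$ is a complete intersection.
\end{corollary}

\begin{proof}
The Serre construction gives $0\to\sO\to\sE\to\sI_Y(e+n+1)\to0$ with $\sE$ a bundle of rank two. Then $H^l_*(\sE)=0$, so $\sE$ splits.
\end{proof}

\begin{remark}\label{limits}
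One zero module is not enough in rank three, as $\Omega^1_{\PP^3}$ shows. The Syzygy Theorem suggests that in rank $r$ one should assume $r-1$ consecutive zero modules. Our argument does not prove this, since (\ref{CG}) is special to rank two. Nor do we know whether Theorem \ref{main} holds for every ramified regular local ring, since Lemmas \ref{translate} and \ref{kunneth} use power series coordinates.
\end{remark}

\section{Lengths of the cohomology modules, with $4c_2>c_1^2$}

We now work on $\PP^n$, $n\ge2$, with $S=\kk[x_0,\dots,x_n]$, and write $h^l_*(\sG)$ for the length of $H^l_*(\sG)$. Proposition \ref{charp} bounds $h^l_*(S^m\sE)$ from above in terms of $h^l_*(\sE)$. We will bound it from below, for large $m$, in terms of Chern classes.

Until Theorem \ref{bound}, $\sE$ is a rank two bundle with $c_1=0$ and $c_2=\delta^2$, where $\delta>0$ is real. The sequences (\ref{CG}) then hold on $\PP^n$. Implied constants may depend on $\sE$, but not on $m$. We start with two standard estimates.

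\begin{lemma}\label{estimates}
{\rm(i)} There is an integer $a\geq 1$ such that $H^i(S^m\sE(t))=0$ if $i>0$ and $t\ge a(m+1)$, and also if $i<n$ and $t\le-a(m+1)$.

{\rm(ii)} Fix a linear space $\Lambda\subseteq\PP^n$ and a constant $b$. For $|t|\le b(m+1)$ and all $i$, we have $\dim H^i(S^m\sE|_\Lambda(t))=O((m+1)^{\dim\Lambda+1})$.
\end{lemma}

\begin{proof}
Take a finite left resolution of $\sE$ by sums of line bundles of degrees $\ge-a_0$. Apply the $m$-th symmetric power and the $m$-th divided power to the associated simplicial sheaf. We get left resolutions of $S^m\sE$ and of $(S^m\sE)^\vee$ by sums of line bundles of degrees $\ge-a_0m$. So neither bundle has higher cohomology in twists $t\ge a_0m$, and (i) follows by Serre duality.

For line bundles $L_1,L_2$ on a projective variety $X$, induction on the dimension gives $\dim H^i(L_1^m\otimes L_2^t)=O((1+|m|+|t|)^{\dim X})$. Apply this to $X=\PP(\sE|_\Lambda)$ to get (ii).
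\end{proof}

Write $[N]=\sum_t(\dim N_t)\zeta^t$ for the Hilbert series of a finitely generated graded module. We regard it both as a Laurent series and as a rational function of $\zeta$. Fix a graded right monad $P$ for $\sE$, and define a Laurent polynomial $c(\zeta)$ by $\sum_i(-1)^i[P^i]=c(\zeta)[S]$. If $h$ is the hyperplane class, then $c(e^{-h})$ is the Chern character $2-\delta^2h^2+\cdots$ of $\sE$. Since $n\ge2$, it follows that for small real $\omega$,
\begin{equation}\label{chern}
c(e^{\sqrt{-1}\,\omega})=2+\delta^2\omega^2+O(\omega^3).
\end{equation}
For $0\le j\le n-1$ and $m\ge0$ put
\begin{gather*}
\Phi_j(\sG)=\sum_{i=0}^j(-1)^{j-i}[H^i_*(\sG)],\\
D_{j,m}=\Phi_j(S^{m+1}\sE)-c\,\Phi_j(S^m\sE)+\Phi_j(S^{m-1}\sE).
\end{gather*}
There is an integer $b\ge1$ such that $D_{j,m}$ is a Laurent polynomial supported in $|t|\le b(m+1)$. Indeed, by Lemma \ref{estimates}(i), the coefficient of $\zeta^t$ vanishes for $t<-b(m+1)$, and for $t>b(m+1)$ it is, up to sign,
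\[
\chi(S^{m+1}\sE(t))-\chi(\sE\otimes S^m\sE(t))+\chi(S^{m-1}\sE(t))=0.
\]

If the coefficients of $D_{j,m}$ were non-negative, its absolute value on the unit circle would be at most $D_{j,m}(1)$. The next lemma, a graded refinement of convexity, says that this is nearly true.

\begin{lemma}\label{circle}
There is a constant $A$ such that for all $m\ge0$ and all complex $\zeta$ with $|\zeta|=1$,
\[
|D_{j,m}(\zeta)|\le D_{j,m}(1)+A(m+1)^{n-1}+A\,|1-\zeta|\,(m+1)^n.
\]
\end{lemma}

\begin{proof}
Put $\sG=S^m\sE$, and let $Q$ be a graded right monad for $\sG$. Let $K$ be a bounded graded free complex in degrees $\le j$ that is quasi-isomorphic to $\tau_{\le j}Q$. Thus $H^i(K)=H^i_*(\sG)$ for $i\le j$.

\medskip\noindent{\bf Step 1.} We write $D_{j,m}=\nu+(1-\zeta)\rho$, where $\nu$ has non-negative coefficients.

The cone of $K\to Q$ has cohomology only in degrees $>j$, and this remains true after tensoring with $P$. So $H^i(P\otimes K)=H^i_*(\sE\otimes\sG)$ for $i\le j$. From $\sum(-1)^i[H^i(P\otimes K)]=c\sum(-1)^i[H^i(K)]$ we then get
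\begin{equation}\label{defect}
\Phi_j(\sE\otimes\sG)-c\,\Phi_j(\sG)=\sum_{i>j}(-1)^{i-j-1}[H^i(P\otimes K)].
\end{equation}
Let $z$ be a new variable of degree one, and let $\sigma$ be the automorphism $x_0\mapsto x_0+z$ of $S'=S[z]$. For a complex $X$ of graded $S$-modules put
\[
\Theta(X)=\sigma^*(X\otimes_SS')\otimes_{S'}(K\otimes_SS').
\]
This is an exact functor. Put $C=\Theta(P)$. The long exact sequence of $0\to C(-1)\xrightarrow{z}C\to P\otimes K\to0$ shows that the right side of (\ref{defect}) equals
\[
[H^{j+1}(C)/zH^{j+1}(C)]+(1-\zeta)\rho,\qquad\text{where }\ \rho=\sum_{i\ge j+2}(-1)^{i-j-1}[H^i(C)].
\]
By (\ref{CG}), $D_{j,m}$ is the sum of (\ref{defect}) and the Hilbert series of the image of $H^j_*(S^{m+1}\sE)\to H^{j+1}_*(S^{m-1}\sE)$. This gives the decomposition.

\medskip\noindent{\bf Step 2.} The coefficients of $\rho$ satisfy $\sum_{t\le2b(m+1)}|\rho_t|=O((m+1)^n)$.

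The complex $\Theta(H^0(P))$ lies in degrees $\le j$. Hence $H^i(C)\cong H^i(\Theta(P/H^0(P)))$ for $i>j$. The complex $P/H^0(P)$ has cohomology of finite length, so it is built from shifts and twists of $\kk$ by finitely many cones, independently of $m$. Also $\Theta(\kk)\cong K/(x_1,\dots,x_n)K$ is obtained from $\bar K=K/(x_1,x_2)K$ by $n-2$ cones. So it suffices to show that, for each fixed integer $b'>a$ and $T=b'(m+1)$,
\begin{equation}\label{small}
\sum_{t\le T}\dim H^i(\bar K)_t=O((m+1)^n)\qquad\text{for all }i\le j.
\end{equation}

Let $\Lambda\cong\PP^{n-2}$ be defined by $x_1=x_2=0$, and put $\bar Q=Q/(x_1,x_2)Q$. The cone of $\bar K\to\bar Q$ has cohomology only in degrees $\ge j-1$. Together with Lemma \ref{monad} on $\Lambda$, this gives injections
\[
H^i(\bar K)\hookrightarrow H^i(\bar Q)\hookrightarrow H^i_*(\sG|_\Lambda)\qquad(i\le j-1).
\]
By Lemma \ref{estimates}(i), the cohomology of $K$, and hence of $\bar K$, vanishes in internal degrees $t\le-a(m+1)$. So Lemma \ref{estimates}(ii) proves (\ref{small}) for $i\le j-1$. The case $i=j$ follows from these, because the sum of Euler characteristics telescopes:
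\[
\sum_{t\le T}\sum_i(-1)^i\dim H^i(\bar K)_t=\chi(\sG(T))-\chi(\sG(T-1)).
\]
The right side is $O((m+1)^n)$, by Lemma \ref{estimates}(ii) for a hyperplane.

\medskip\noindent{\bf Step 3.} By Step 2, there is an integer $T$ between $b(m+1)$ and $2b(m+1)$ with $\rho_T=O((m+1)^{n-1})$. Since $D_{j,m}$ has no terms of degree greater than $T$,
\[
D_{j,m}(\zeta)=\sum_{t\le T}\nu_t\zeta^t+(1-\zeta)\sum_{t<T}\rho_t\zeta^t+\rho_T\zeta^T.
\]
Setting $\zeta=1$ gives $\sum_{t\le T}\nu_t=D_{j,m}(1)-\rho_T$. As $\nu_t\ge0$, for $|\zeta|=1$ we obtain
\[
|D_{j,m}(\zeta)|\le D_{j,m}(1)+2|\rho_T|+|1-\zeta|\sum_{t<T}|\rho_t|,
\]
and Step 2 finishes the proof.
\end{proof}

\begin{proposition}\label{growth}
For $1\le l\le n-1$,
\[
\limsup_{m\to\infty}\frac{h^l_*(S^m\sE)}{m^{n+2}}\ \ge\ \frac{2\,\delta^{n+1}}{(n+2)!}.
\]
\end{proposition}

\begin{proof}
Let $\zeta=e^{\sqrt{-1}\,\omega}$ with $\omega>0$ small. By (\ref{chern}), the equation $y^2-c(\zeta)y+1=0$ has a root $y=1-\delta\omega+O(\omega^2)$. Put $r=|y|$. Then $r<1$, and $1-r\sim\delta\omega$ as $\omega\to0$.

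By Lemma \ref{estimates}, $(1-\zeta)^{n+1}\Phi_j(S^m\sE)$ is a Laurent polynomial with $O(m+1)$ terms, whose coefficients are bounded by a polynomial in $m$. So for our fixed $\zeta\ne1$ the series $\sum_m\Phi_j(S^m\sE)(\zeta)\,y^m$ converges absolutely. Multiplying it by $y^2-c(\zeta)y+1=0$ gives
\[
\sum_{m\ge0}D_{j,m}(\zeta)\,y^{m+1}=-\Phi_j(\sO)(\zeta)=\frac{(-1)^{j+1}}{(1-\zeta)^{n+1}}.
\]
Take absolute values and apply Lemma \ref{circle}. Each of its two error terms contributes $O(\omega^{-n})$. Hence, as $\omega\to0$,
\begin{equation}\label{mass}
\sum_{m\ge0}D_{j,m}(1)\,r^{m+1}\ge(1+o(1))\,\omega^{-n-1}=(1+o(1))\frac{\delta^{n+1}}{(1-r)^{n+1}}.
\end{equation}

Put $u_m=h^l_*(S^m\sE)$, so that $u_{-1}=u_0=0$. Since $\Phi_l(\sG)+\Phi_{l-1}(\sG)=[H^l_*(\sG)]$ and $c(1)=2$, we have
\[
D_{l,m}(1)+D_{l-1,m}(1)=u_{m+1}-2u_m+u_{m-1}.
\]
Adding (\ref{mass}) for $j=l$ and $j=l-1$ therefore gives
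\[
(1-r)^2\sum_{m\ge0}u_mr^m\ge(2+o(1))\frac{\delta^{n+1}}{(1-r)^{n+1}}.
\]
Since $\sum_m m^{n+2}r^m\sim(n+2)!\,(1-r)^{-n-3}$ as $r\to1$, the proposition follows.
\end{proof}

\begin{theorem}\label{bound}
Let $\sE$ be a rank two bundle on $\PP^n$, $n\ge2$, whose Chern classes satisfy $4c_2>c_1^2$. Then for every $l$ with $1\le l\le n-1$,
\[
h^l_*(\sE)\ \ge\ \frac{\gamma}{(n+2)!}\Bigl(c_2-\frac{c_1^2}4\Bigr)^{(n+1)/2},
\]
where $\gamma=4$ in characteristic zero and $\gamma=2p^{-n-1}$ in characteristic $p$.
\end{theorem}

\begin{proof}
Pulling back by the flat map $x_i\mapsto x_i^2$ multiplies both sides by $2^{n+1}$ and makes $c_1$ even. Twisting changes neither side. So we may assume that $c_1=0$ and $c_2=\delta^2$. Put $u_m=h^l_*(S^m\sE)$. By Proposition \ref{growth}, it is enough to show that $\limsup u_m/m^{n+2}\le2u_1/\gamma$.

\medskip\noindent{\bf Case 1.} The characteristic is $p>0$.

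For $m\ge2$, choose a power $q$ of $p$ with $m\le q<pm$. Proposition \ref{charp} gives $u_m\le p^{n+1}m^{n+2}u_1$, as required.

\medskip\noindent{\bf Case 2.} The characteristic is zero.

The bundle $\sE$ comes from a bundle on $\PP^n_B$, for a finitely generated subring $B\subset\kk$. By relative Serre vanishing and duality, there is a finite set of twists outside which no fibre $\sE_s$ has intermediate cohomology. After inverting an element of $B$, we may therefore assume that $h^l_*(\sE_s)=u_1$ for all $s\in\operatorname{Spec}B$. Every sufficiently large prime is the residue characteristic of some $s$.

For large $m$, let $p$ be the least prime $\ge m$, and choose $s$ of residue characteristic $p$. In characteristic zero $(S^m\sE)^\vee\cong S^m\sE$. So semicontinuity and Proposition \ref{charp} give
\[
2u_m\le h^l_*(S^m\sE_s)+h^l_*((S^m\sE_s)^\vee)\le m\,p^{n+1}u_1.
\]
By the prime number theorem $p/m\to1$. Hence $\limsup u_m/m^{n+2}\le u_1/2$.
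\end{proof}

\begin{remark}
Pulling back by $x_i\mapsto x_i^e$ multiplies $h^l_*(\sE)$ by $e^{n+1}$ and multiplies $c_2-c_1^2/4$ by $e^2$. So the exponent $(n+1)/2$ cannot be raised on any $\PP^n$ that carries a rank two bundle with $4c_2>c_1^2$. We do not claim that the constant is optimal.
\end{remark}

\end{document}
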